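\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{ex}[equation]{Example}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\fS}{\mathfrak S}
\newcommand{\hb}{\hbar}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ot}{\otimes}
\newcommand{\M}{\mathbf M}
\newcommand{\m}{\mathsf m}
\newcommand{\rr}{\mathbf r}
\newcommand{\W}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
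\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\Zo}{\mathring Z}
\newcommand{\coH}{\mathsf H}
\newcommand{\bH}{\mathbf H}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\kalg}{\kappa^{\mathrm{alg}}}
\newcommand{\ktop}{\kappa^{\mathrm{top}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\gr}{gr}

\title{Universal Verma modules and Kac--Moody affine Grassmannian slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a symmetric Kac--Moody algebra. We compute the cofiber of the
intersection complex at the vertex of a dominant affine Grassmannian slice of
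$\g$ (a quiver Coulomb branch), equivariantly for the torus and for loop
rotation. It is a module of intertwining operators between universal Verma
modules of $\g$. This extends the theorem of Ginzburg and Riche from finite type
to all symmetric types. Forgetting loop rotation, we obtain the description of
these cofibers predicted by Muthiah and Nakajima. We also prove a version for
slices that are not dominant.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Ginzburg and Riche \cite{GR} computed the cofibers of spherical perverse sheaves
on the affine Grassmannian of a reductive group, equivariantly for a maximal
torus and loop rotation. The answer is a module of intertwining operators between
universal Verma modules of the dual Lie algebra. Their isomorphism accounts at
once for the Brylinski--Kostant filtration and for the geometric form of the
dynamical Weyl group \cite{BF2}.

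For a Kac--Moody algebra $\g$ the Schubert varieties of the affine Grassmannian
are infinite dimensional, and one works with transversal slices instead. These
were introduced in affine type by Braverman and Finkelberg \cite{BF1}. For every
symmetric $\g$ they were defined by Braverman, Finkelberg and Nakajima as Coulomb
branches \cite{BFN2,Fi}. The purpose of this paper is to prove the
Ginzburg--Riche isomorphism for these slices.

\subsection{}
Let $\g$ be a symmetric Kac--Moody algebra with positive part $\n$. Let $V$ be
the simple module of dominant integral highest weight $\la$, and let
$\mu\le\la$. We compare two graded modules over $S=\C[\nu_i,\hb]$, where $i$ runs
over the simple roots.

The first is algebraic. Let $\M(\nu)$ be the universal Verma module over the Rees
algebra $U_\hb(\g)$, and put
\[
\cM^{\mathrm{alg}}_{\la,\mu}=\Hom_{U_\hb(\g)\ot_{\C[\hb]} S}\bigl(\M(\nu+\hb\mu),\,V\ot\M(\nu)\bigr).
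\]
Taking the expectation value of an intertwiner embeds it in $V_\mu\ot S$.

The second is topological. The slice $\W^\la_\mu$ carries an action of a torus
$A=T\times\Gm$ with $\coH^\bullet_A(\mathrm{pt})=S$, and it has at most one fixed
point $o$. The equivariant cofiber of $\IC$ at $o$ maps to the equivariant
hyperbolic stalk.

\subsection{}
Our main result is the following (see Theorem \ref{main}).

\begin{thm*}
The hyperbolic stalk of $\IC(\W^\la_\mu)$ can be identified with $V_\mu$ in such
a way that, for every dominant weight $\mu$ of $V$,
\[
\coH^\bullet_A\bigl(i_o^!\,\IC(\W^\la_\mu)\bigr)=\cM^{\mathrm{alg}}_{\la,\mu}
\qquad\text{inside } V_\mu\ot S .
\]
For arbitrary $\mu\le\la$ the same holds with the cofiber replaced by the
equivariant intersection cohomology with compact supports of $\W^\la_\mu$, modulo
torsion.
\end{thm*}

\subsection{}
There is a classical analogue, in which $A$ is replaced by $T$ and $\M(\nu)$ by
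$\Sym(\g/\n)$; see Theorem \ref{classical}. For dominant $\mu$ this description
of the cofiber was conjectured by Muthiah and Nakajima, and a proof in affine
type $A$ is sketched in \cite{N2}. To our knowledge the statement with loop
rotation was known only in finite type.

In \cite{N2} the identification of the hyperbolic stalk with $V_\mu$ is taken
from the conjectural geometric Satake correspondence of \cite{BFN2}, which was
established in affine type $A$ in \cite{N1}. We do not assume that conjecture:
the identification is constructed during the proof. We have not compared it with
the one prescribed in \cite{BFN2}. We also do not treat the compatibilities with
convolution and with the Weyl group that are proved in \cite{GR}.

\subsection{}
The proof in \cite{GR} reduces to semisimple rank one, using that every root is
conjugate to a simple root. Here the intertwiners also have poles on hyperplanes
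attached to imaginary roots, and no such reduction is available. We proceed in
three steps.

First, we control $\IC$ along the boundary of the zastava space $Z^\al$ of an
arbitrary quiver without loops. No moduli interpretation is needed: a Hamiltonian
flow pulls the defect away from the rest of the divisor, and factorization then
applies. Second, we show that the equivariant cofibers of zastava spaces form the
lattice $\M(\nu)$. The main point is that imaginary roots contribute no new
generators, which comes down to Artin vanishing on open zastava. Third, we apply
this to the quiver with one more vertex, as in Crawley-Boevey's treatment of
framings \cite{CB}. This produces $V\ot\M(\nu)$, and a weight argument picks out
the intertwiners.

The second step has well-known precedents. Chevalley generators were realized as
extensions between $\IC$ sheaves of zastava spaces by Feigin, Finkelberg,
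Kuznetsov and Mirkovi\'c \cite{FFKM} in finite type, and our proof of the
commutation relation adapts their use of support estimates. For affine type see
\cite{BFG}, and \cite{Br} for Verma modules in equivariant intersection
cohomology. The maps that add a defect are studied for Coulomb branches in
\cite{MW}, and the flow in Proposition \ref{vanishing} appears in finite type in
\cite{KPW}. A different approach to the Satake equivalence for Kac--Moody groups
is developed in \cite{BV}.

\subsection{Description of the paper}
Section \ref{sec:statement} contains the definitions and precise statements. The
three steps above occupy Sections \ref{sec:zastava}, \ref{sec:verma} and
\ref{sec:proofs}. Section \ref{sec:appl} gives an application to intertwining
operators. Two explicit computations are placed in Appendix \ref{app}.

\subsection{Conventions}\label{conv}
Varieties and coefficients are complex. The complex $\IC_X$ is perverse. Weights
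are those of mixed Hodge modules \cite{Sa}; when $\dim X$ is even we twist
$\IC_X$ to have weight $0$. Cohomology is \emph{pure} if its degree $k$ part has
weight $k$. We write $\coH_{c,A}$ for equivariant cohomology with compact
supports, and we omit $*$-restrictions of complexes from the notation. We use the
following standard facts.
\begin{enumerate}
\item[(a)] If $X$ is affine and $\cF\in{}^pD^{\ge m}$, then $\coH^k_c(X,\cF)=0$
for $k<m$ (Artin vanishing).
\item[(b)] Let $\Gm$ contract an affine variety onto its fixed locus, with
inclusion $i$ and retraction $\tau$. On equivariant complexes $\tau_*\cong i^*$
and $\tau_!\cong i^!$, so these functors preserve purity. More generally,
hyperbolic restriction preserves purity, and Verdier duality exchanges the
hyperbolic restrictions for opposite cocharacters \cite{Bra}.
\item[(c)] If $\coH_c(X,\cF)$ is pure, or lives in one degree, then
$\coH_{c,A}(X,\cF)$ is free over $\coH_A(\mathrm{pt})$ with fiber
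$\coH_c(X,\cF)$ at the origin.
\item[(d)] The localization theorem holds. If $X$ has an invertible function that
transforms by a character $\chi$, then $c_1(\chi)$ kills $\coH_{c,A}(X,\cF)$.
\end{enumerate}
A \emph{cone} is an affine variety that a cocharacter of $A$ contracts to a point.

\section{Statement of the main results}\label{sec:statement}

\subsection{Asymptotic Verma modules}\label{ss:verma}
Let $(c_{ij})_{i,j\in I}$ be a symmetric generalized Cartan matrix, and let $\g$
be the derived Kac--Moody algebra, with generators $e_i,f_i,h_i$. It is graded by
the root lattice, on which $(\al_i,\al_j)=c_{ij}$. Let $Q_+$ be the positive cone
and $|\al|$ the height of $\al$. The algebra $S=\C[\nu_i,\hb]$ has generators of
degree $2$, and $K$ is its fraction field. For $\al=\sum v_i\al_i$ put
\[
\ell_\al=\textstyle\sum_i v_i\nu_i-\hb\bigl(\tfrac12(\al,\al)-|\al|\bigr).
\]

The algebra $U_\hb(\g)$ is generated by $\g$, in degree $2$, with relations
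$xy-yx=\hb[x,y]$. Let $\M=\M(\nu)$ be the module induced from $S$, on which $\n$
acts by $0$ and $h_i$ by $\nu_i$. It is a sum of free $S$-modules $\M_\al$ of
weight $-\al$, for $\al\in Q_+$. We always let $x\in\n$ act on $\M$ by
$\hb^{-1}x$. This is an action of the Lie algebra $\n$, of degree $0$, and
\begin{equation}\label{rel}
e_jf_i-f_ie_j=\delta_{ij}\bigl(\nu_i-\hb(\al,\al_i)\bigr)
=\delta_{ij}(\ell_{\al+\al_i}-\ell_\al)\qquad\text{on }\M_\al .
\end{equation}
Put $\M^\vee_\al=\Hom(U(\n)_\al,S)$. The Shapovalov map $\M\to\M^\vee$ sends $m$
to $u\mapsto um\in\M_0=S$. By Kac and Kazhdan \cite{KK}, its determinant in each
weight is a nonzero constant times a product of forms $\ell_\be$ with $\be\ne0$.
So it is injective, also modulo $\hb$, and we regard $\M$ as a submodule of
$\M^\vee$.

Fix a dominant weight $\la$, put $\la_i=\la(h_i)$, and let $V$ be the
corresponding simple module, placed in degree $0$. Fix $\al\in Q_+$ and put
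$\mu=\la-\al$. Write $(V\ot\M)_\al=\bigoplus_\be V_{\la-\be}\ot\M_{\al-\be}$.
Evaluation on the highest weight vector identifies the module of the introduction
with
\[
\cM^{\mathrm{alg}}_{\la,\mu}=(V\ot\M)_\al^{\n}.
\]
Let $\kalg$ be its projection to $V_\mu\ot\M_0=V_\mu\ot S$. Since $\M^\vee$ is
coinduced, the same projection gives
\begin{equation}\label{cofree}
(V\ot\M^\vee)^\n_\al\xrightarrow{\ \sim\ }V_\mu\ot S .
\end{equation}
Hence $\kalg$ is injective.

\subsection{Slices}\label{ss:slices}
Let $\Sigma$ be a set with a coloring $r\mapsto\bar r\in I$, having $v_i$
elements of color $i$. Write $c_{rs}=c_{\bar r\bar s}$, and
$[J]=\sum_{r\in J}\al_{\bar r}$ for $J\subset\Sigma$. The group $\fS$ of
permutations preserving colors acts on $\C(w_r)[y_r^{\pm1}]_{r\in\Sigma}$. The
variety $\bA^\al=\Spec\C[w]^{\fS}$ parametrizes colored divisors of degree $\al$
on $\bA^1$.

Order $I$. Put $\psi_{rs}=\psi_{sr}=(w_s-w_r)^{c_{rs}}$ if $\bar r<\bar s$, and
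$\psi_{rs}=-(w_r-w_s)^2$ if $\bar r=\bar s$. For $n\in\Z^\Sigma$ put
\[
\rr^n=y^n\prod_{\{r,s\}}\psi_{rs}^{\min(n_r,n_s)}\prod_r w_r^{\la_{\bar r}\max(0,-n_r)} .
\]
For $0\le\ga\le\al$ and $f\in\C[\bA^\ga\times\bA^{\al-\ga}]$, the \emph{monopole
operators} are
\[
\m^\pm_\ga(f)=\sum_{[J]=\ga}f(J)\,\rr^{\pm1_J},
\]
where $f(J)$ is $f$ evaluated on the $w_r$ with $r\in J$ and the $w_r$ with
$r\notin J$.

We use the following facts from \cite[\S6]{BFN1} and \cite{We}. The formulas are
those of \cite[\S2.3]{MW}, up to signs and after rescaling each $y_r$ by a
rational function of $w$. The monopole operators generate the coordinate ring of
the Coulomb branch of the quiver gauge theory with dimension vector $\al$ and
framing $\la$. This irreducible affine variety of dimension $2|\al|$ is the slice
$\W^\la_\mu$. Its coordinate ring is closed under the Poisson bracket
\begin{equation}\label{poisson}
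\{w_r,w_s\}=0,\qquad\{y_r,w_s\}=\delta_{rs}y_r,\qquad
\{y_r,y_s\}=-c_{rs}\frac{y_ry_s}{w_r-w_s}\quad(r\neq s).
\end{equation}
The case $\ga=0$ gives a map $\pi:\W^\la_\mu\to\bA^\al$.

Let $T=\Gm^I$ and $A=T\times\Gm$. The element $(t,s)\in A$ acts on points by
$y_r\mapsto t_{\bar r}y_r$ and $w_r\mapsto s^{-1}w_r$. We identify
$\coH_A(\mathrm{pt})$ with $S$ by $\nu_i=c_1(t_i)$ and $\hb=c_1(s)$. Let
$R^\la_\mu\subset\W^\la_\mu$ be the common zero set of the $\m^+_\ga(f)$ with
$\ga\ne0$. It consists of the points that have a limit under
$(t,\dots,t)\in T$ as $t\to\infty$. The \emph{hyperbolic stalk} is
\[
\Phi^\la_\mu=\coH_c(R^\la_\mu,\IC_{\W^\la_\mu}).
\]
The next lemma is proved in \S\ref{ss:vertex}.

\begin{lem}\label{slices}
\begin{enumerate}
\item The slice has at most one $T$-fixed point $o$. The space $\Phi^\la_\mu$ is
pure, and its Poincar\'e polynomial is symmetric about degree $0$.
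\item If $\mu$ is dominant and $V_\mu\neq0$, then $\W^\la_\mu$ is a cone with
vertex $o$. In particular $\coH_A(i_o^!\IC)=\coH_{c,A}(\W^\la_\mu,\IC)$, and this
module is pure and free.
\end{enumerate}
\end{lem}

\begin{thm}\label{main}
For every $\mu\le\la$ the space $\Phi^\la_\mu$ lives in degree $0$, and there is
an isomorphism $\Phi^\la_\mu\cong V_\mu$ with the following property. The
restriction map
\[
\ktop:\coH_{c,A}(\W^\la_\mu,\IC)\longrightarrow\coH_{c,A}(R^\la_\mu,\IC)=V_\mu\ot S
\]
has the same image as $\kalg$, and its kernel is the torsion submodule. In
particular, if $\mu$ is a dominant weight of $V$, there is an isomorphism of
graded $S$-modules
\[
\coH_A(i_o^!\IC)\cong\cM^{\mathrm{alg}}_{\la,\mu}
\]
that carries $\ktop$ to $\kalg$.
\end{thm}

\subsection{Classical analogue}
Put $\bar S=S/\hb=\coH_T(\mathrm{pt})$. We have $\M/\hb\M=\Sym(\g/\n)$. Put
\[
\overline\cM{}^{\mathrm{alg}}_{\la,\mu}=\bigl(V\ot\Sym(\g/\n)\bigr)^\n_\al .
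\]
As above, this module embeds in $V_\mu\ot\bar S$. In finite type it is
$\bigl(V\ot\Gamma(\widetilde\g,\cO(\mu))\bigr)^G$, where $\widetilde\g$ is the
Grothendieck--Springer resolution.

\begin{thm}\label{classical}
With the same isomorphisms $\Phi^\la_\mu\cong V_\mu$, the restriction map
$\coH_{c,T}(\W^\la_\mu,\IC)\to V_\mu\ot\bar S$ has image
$\overline\cM{}^{\mathrm{alg}}_{\la,\mu}$, and its kernel is the torsion
submodule. If $\mu$ is a dominant weight of $V$, then
$\coH_T(i_o^!\IC)\cong\overline\cM{}^{\mathrm{alg}}_{\la,\mu}$.
\end{thm}

\section{Geometry of zastava spaces}\label{sec:zastava}

In Sections \ref{sec:zastava} and \ref{sec:verma} we take $\la=0$. Put
$\Zo^\al=\W^0_{-\al}$ and $\cA_\al=\C[\Zo^\al]$. The \emph{zastava space} is
$Z^\al=\Spec\cA^+_\al$, where $\cA^+_\al$ is generated by the $\m^+_\ga(f)$. It
is a cone, and $T$ contracts it onto a copy of $\bA^\al$. The group $\Ga$ acts on
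both varieties by \emph{translation} of all the $w_r$.

The function $F_\al=\m^+_\al(1)=\rr^{1_\Sigma}$ transforms by the character of
class $\ell_\al$. Since $\rr^{-1_J}=\rr^{1_{\Sigma\setminus J}}/F_\al$, we have
$\Zo^\al=\{F_\al\ne0\}\subset Z^\al$.

\subsection{Leading terms and factorization}

\begin{lem}\label{local}
Let $\cO$ be the local ring of $\C[w]$ at the prime $(w_r-w_s)$.
\begin{enumerate}
\item If $\bar r\ne\bar s$, then
$\cO\cA_\al=\bigoplus_n\cO\,y^n(w_r-w_s)^{c_{rs}\min(n_r,n_s)}$.
\item If $\bar r=\bar s$, put $x_r=(w_r-w_s)y_r$ and $x_s=(w_s-w_r)y_s$. Then
$\cO\cA_\al$ is generated over $\cO$ by $x_r^{\pm1}$, $x_s^{\pm1}$,
$(x_r-x_s)/(w_r-w_s)$, and the $y_t^{\pm1}$ with $t\ne r,s$.
\end{enumerate}
At every other prime of height one we get the ring of Laurent polynomials in $y$.
\end{lem}

\begin{proof}
Over the local ring, the functions $f(J)$ separate the subsets $J$. The only
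exception is that in case (2) they do not separate $J$ from its image $J^\sigma$
under the transposition $\sigma$ of $r$ and $s$. Outside case (2) the algebra is
therefore generated by the $\rr^{\pm1_J}$, which gives the claim.

In case (2) it is generated by the $\rr^{\pm1_J}$ with $J=J^\sigma$, and by
$w_r^k\rr^{\pm1_J}+w_s^k\rr^{\pm1_{J^\sigma}}$ with $r\in J$, $s\notin J$ and
$k=0,1$. Up to monomials in the other $y_t$, the former are unit multiples of $1$
or $(x_rx_s)^{\pm1}$. The latter have the form
$(gx_r^{\pm1}-g^\sigma x_s^{\pm1})/(w_r-w_s)$ with $g\in\cO$. All these lie in
the stated algebra. Conversely, $J=\{t\},\{r\},\{r,s\}$ yield its generators.
\end{proof}

The \emph{support} of $u=\sum u_n(w)y^n$ is the set of $n$ with $u_n\neq0$. We
use the dominance order on $\Z^\Sigma$, the coweight lattice of
$\prod\mathrm{GL}_{v_i}$. For dominant $n$ and $k\geq1$ put
$J_{\pm k}=\{r:\pm n_r\ge k\}$. A \emph{standard product} of type $n$ is a
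product of the form
$f_0\prod_{k\ge1}\m^+_{[J_k]}(f_k)\,\m^-_{[J_{-k}]}(f_{-k})$, with
$f_0\in\C[\bA^\al]$ and empty sets omitted.

\begin{lem}\label{leading}
Let $u\in\cA_\al$. If $n$ is maximal among the dominant elements of its support,
then $u_ny^n\in\C[w]^{\fS_n}\rr^n$. The element $u$ is a sum of standard
products, each of type at most some dominant element of its support. The algebra
$\cA_\al$ is free over $\C[\bA^\al]$, and $\cA^+_\al$ consists of the elements
with support in $\Z_{\ge0}^\Sigma$.
\end{lem}

\begin{proof}
The divisibility by $\rr^n$ can be checked at primes of height one, and only case
(2) of Lemma \ref{local} needs an argument. Put $d=|n_r-n_s|$. Consider the terms
of $u$ whose exponents lie on the line through $n$ in the direction
$1_{\{r\}}-1_{\{s\}}$. Their sum lies in $\cO\cA_\al$, and by maximality and
symmetry their exponents lie between $n$ and $\sigma n$. Up to a monomial, this
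sum is thus a polynomial of degree at most $d$ in $x_r/x_s=1+(w_r-w_s)\tau$ which
lies in $\cO[\tau]$. So its coefficients have poles of order at most $d$. This is
the required bound, because $\rr^n$ contains the factor
$x_r^{n_r}x_s^{n_s}(w_r-w_s)^{-d}$.

A standard product of type $n$ has support in the convex hull of $\fS n$, and its
$y^n$-term is $f_0\prod_{k\neq0}f_k(J_k)\,\rr^n$. These coefficients span
$\C[w]^{\fS_n}$. Indeed, the monic polynomial attached to a level set of $n$ is an
exact quotient of those attached to $\Sigma$ and the $J_{\pm k}$. Induction on the
dominance order gives the second assertion. It also gives a filtration of
$\cA_\al$ with free quotients $\C[w]^{\fS_n}$, and the description of
$\cA^+_\al$.
\end{proof}

For varieties over $\bA^\be\times\bA^\ga$, the subscript ``disj'' denotes the
locus where the two divisors have disjoint supports.

\begin{cor}\label{fact}
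If $\al=\be+\ga$, the identity in the coordinates $w,y$ is an isomorphism
\[
(Z^\be\times Z^\ga)_{\mathrm{disj}}\cong Z^\al\times_{\bA^\al}(\bA^\be\times\bA^\ga)_{\mathrm{disj}},
\]
and likewise for $\Zo$. In particular we get an $A$-equivariant \'etale map
$\varphi:(Z^\be\times Z^\ga)_{\mathrm{disj}}\to Z^\al$.
\end{cor}

\begin{proof}
For $\Zo$, both coordinate rings are free over the base. After extending scalars
to $\C[w]$ they agree at each prime of height one, by Lemma \ref{local}. So they
are equal. Now take the elements with nonnegative support.
\end{proof}

\subsection{The defect stratification}
Let $\al=\be+\ga$, and split $\Sigma=\Sigma'\sqcup\Sigma''$ accordingly. Setting
$y_s=0$ for $s\in\Sigma''$ takes monopole operators to monopole operators or to
zero. This defines a finite $A$-equivariant map
$\iota:Z^\be\times\bA^\ga\to Z^\al$.

\begin{lem}\label{strata}
The map $\iota$ embeds $\Zo^\be\times\bA^\ga$ as a locally closed subvariety
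$Z^\al_\be$. These subvarieties, for $0\le\be\le\al$, partition $Z^\al$. There is
a vector field near $Z^\al_\be$ that is tangent to it and generates translation
of the factor $\Zo^\be$.
\end{lem}

We call the second component of a point of $Z^\al_\be$ its \emph{defect}.

\begin{proof}
An element is killed by $\iota^*$ exactly when each $n$ in its support satisfies
$[\supp n]\not\le\be$. For nonnegative $n$, the degree $[\supp n]$ can only grow
when $n$ decreases in the dominance order. So by Lemma \ref{leading} the kernel
of $\iota^*$ is generated by the $\m^+_\varepsilon(f)$ with
$\varepsilon\not\le\be$. Since $\iota^*\m^+_\be(f)=fF_\be$, the map $\iota^*$
becomes surjective after inverting $\m^+_\be(1)$. This proves the first claim.

Given $x\in Z^\al$, consider the $\varepsilon$ such that
$\m^+_\varepsilon(f)(x)\ne0$ for some $f$. By Lemma \ref{leading}, a product
$\m^+_\varepsilon(f)\m^+_{\varepsilon'}(f')$ lies in the ideal generated by
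monopole operators whose degree is at least both $\varepsilon$ and
$\varepsilon'$. Hence there is a greatest such $\varepsilon$, say $\be$. Then $x$
is in the image of $Z^\be\times\bA^\ga$, and $F_\be$ does not vanish at its
preimage. So $x$ lies in $Z^\al_\be$, and in no other stratum.

The bracket \eqref{poisson} preserves $\cA^+_\al$. The map $\iota^*$ is Poisson
when $\C[\bA^\ga]$ is made central. On $\Zo^\be$ one has $\{F_\be,w_r\}=F_\be$
and $\{F_\be,y_r\}=0$. So the Hamiltonian vector field of $\log\m^+_\be(1)$ has
the required properties.
\end{proof}

\subsection{The intersection complex along the strata}
Put $\cI_\al=\IC_{Z^\al}$, $\cP_\al=\cI_\al|_{\bA^\al}$ and
$C_\al=\coH_c(\bA^\al,\cP_\al)$. By \S\ref{conv}(b), $\cP_\al$ and $C_\al$ are
pure.

\begin{lem}\label{along}
Let $\al=\be+\ga$.
\begin{enumerate}
\item At a divisor with $l$ distinct points, the stalk of $\cP_\ga$ lives in
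degrees $\le-2l$. Hence $C_\ga$ lives in degrees $\le0$.
\item As complexes of sheaves,
$\cI_\al|_{Z^\al_\be}\cong\IC_{\Zo^\be}\boxtimes\cP_\ga$.
\item Suppose that $C_\ga$ lives in degree $0$, and let $p:Z^\al_\be\to\Zo^\be$
be the projection. Then $p_!\cI_\al\cong\IC_{\Zo^\be}\ot C_\ga$, equivariantly
and compatibly with weights.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By factorization we may assume $l=1$. The point then moves under translation
in a curve in $Z^\ga$, and $\dim Z^\ga\geq 2$. So the claim is the support
condition for $\IC$. The divisors with $l$ points form a variety of dimension
$l$, which gives the bound for $C_\ga$.

(2) We may assume $\be\ne0$. The center of mass of the first divisor gives
$Z^\al_\be=\bA^1\times B$, with translation acting on $\bA^1$. Local flows of a
vector field are analytic automorphisms, so they preserve $\cI_\al$. By Lemma
\ref{strata}, the left side of (2) is therefore pulled back from $B$. So is the
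right side. Factorization identifies the two sides over the disjoint locus. That
locus admits a continuous section over $B$: translate the first divisor far away.
Restricting to this section and pulling back gives the isomorphism.

(3) By (2), $p_!\cI_\al$ is the perverse sheaf $\IC\ot C_\ga$, whose equivariant
structure is unique. As a Hodge module it is $\IC\ot H$ for some mixed Hodge
structure $H$. The complex $\cI_\al|_{Z^\al_\be}$ is pulled back from $B$ also as
a complex of Hodge modules, because this can be tested on an adjunction map. So
for a smooth point $x\in\Zo^\be$, its restrictions to the fibers of $p$ over the
translates of $x$ are all isomorphic. Each agrees with $\IC_x\ot\cP_\ga$ on the
open set of divisors disjoint from that translate, and these sets cover
$\bA^\ga$. Thus $H$ and $C_\ga$ have the same class in the Grothendieck group, so
$H$ has weight $0$.
\end{proof}

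The isomorphism in (2) is natural in the following sense. A morphism between
complexes pulled back from $B$ is itself pulled back from $B$, so it can be read
off on the disjoint locus.

\subsection{A vanishing theorem}
We return for a moment to general $\la$. Grade $\C[\W^\la_\mu]$ by $\deg w_r=2$
and $\deg y_r=\mu_{\bar r}+2$, where $\mu_i=\mu(h_i)$. This grading comes from a
cocharacter of $A$. Let $\ga=\sum t_iv_i\al_i$ with $0\le t_i\le1$. Then
$\m^\pm_\ga(1)$ has degree
\begin{equation}\label{Delta}
\sum_i\la_it_iv_i-(\ga,\al-\ga)
=\sum_iv_i\bigl(\la_it_i^2+\mu_it_i(1-t_i)\bigr)-\sum_{i<j}c_{ij}v_iv_j(t_i-t_j)^2 .
\end{equation}
The right side is nonnegative when $\mu$ is dominant.

\begin{prop}\label{vanishing}
Let $\al\ne0$. Then $\coH^k_c(\Zo^\al,\IC)=0$ for $k\le0$, and also for $k=1$
unless $\al$ is a simple root.
\end{prop}

\begin{proof}
Suppose first that $\al=n\al_i$. Then $\Zo^\al$ is the smooth variety of based
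rational maps $\mathbb P^1\to\mathbb P^1$ of degree $n$ \cite{BFN2}. It has the
rational cohomology of a circle \cite{CCMM}. So only $k=2n-1$ and $k=2n$
contribute. From now on $\al$ involves at least two colors. For a color $j$
occurring in $\al$, translation gives $\Zo^\al=\bA^1\times X_j$, where
$X_j=\{\sum_{\bar r=j}w_r=0\}$. We must show that $\coH_c^{k}(X_j,\IC)=0$ for
$k\le0$, for one choice of $j$.

Suppose that $(\al,\al_i)\le0$ for all $i$. By \eqref{Delta} the grading is
nonnegative, so it contracts $X_j$ onto a closed subvariety $i:X^0\hookrightarrow X_j$.
This subvariety is proper, since $\m^+_{\al_j}(1)$ is translation invariant,
nonzero, and of positive degree. Hence $i^!\IC\in{}^pD^{\ge1}$. Now apply
\S\ref{conv}(a) and (b).

Suppose finally that $(\al,\al_i)\ge1$ for some $i$, and choose $j\neq i$. The
derivation $\partial=\{\m^+_{\al_i}(1),-\}$ preserves $X_j$. By Lemma
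\ref{A:slice} some function satisfies $\partial\tau=1$. If $\partial$ is locally
nilpotent, it follows that $X_j=\bA^1\times X'$ with $X'$ affine, and Artin
vanishing on $X'$ concludes the proof.

To prove local nilpotence, fix $r$ of color $i$. For $u=\sum u_ny^n$ put
\[
d(u)=\max_n\Bigl(\deg_{w_r}u_n-\sum_{s\ne r}c_{rs}n_s\Bigr).
\]
We have $\partial=\sum_{\bar s=i}\{y_s,-\}$. By \eqref{poisson}, the term $s=r$
lowers $d$ by at least $1$, and the other terms lower it by at least $2$. On the
other hand let $0\neq u\in\cA_\al$. By Lemma \ref{leading} and symmetry, $u$ has
a nonzero term in $\C[w]\rr^n$ for some $n$ such that $n_r$ is largest among the
coordinates of color $i$. Therefore
\[
d(u)\ge d(\rr^n)=-\sum_{s\ne r}c_{rs}\max(0,n_s-n_r)\ge0 .
\]
So a power of $\partial$ kills $u$.
\end{proof}

\section{Zastava spaces and the universal Verma module}\label{sec:verma}

\subsection{Construction of the operators}
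For $j\in I$ consider the finite map
$\iota_j:Z^{\al-\al_j}\times\bA^1\to Z^\al$, which is birational onto a divisor.
Put
\[
\cF_j=\cI_{\al-\al_j}\boxtimes\C_{\bA^1}[2],\qquad\cI^j_\al=\iota_{j*}\cF_j .
\]
Thus $\cI_\al^j[-1]$ is the intersection complex of that divisor. Write points of
the source as $(x,z)$. Let $E$ be the divisor where $z$ lies in the support of
$\pi(x)$, and $U$ its complement. Let $E^\circ\subset E$ be the open subset where
$x\in\Zo^{\al-\al_j}$ and $\pi(x)$ consists of $|\al|-1$ distinct points.

\begin{lem}\label{support}
Local $\Hom$ groups with supports, equivariant or not, satisfy
\[
\Hom^k_E(\iota_j^*\cI_\al,\cF_j)=0\quad(k\le1),\qquad
\Hom^k_{E\setminus E^\circ}(\iota_j^*\cI^i_\al,\cF_j)=0\quad(k\le2).
\]
\end{lem}

\begin{proof}
Suppose that on a locally closed subset the $*$-restriction of the source lies in
${}^pD^{\le-a}$ and the $!$-restriction of the target lies in ${}^pD^{\ge b}$.
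Then this subset contributes only in degrees $k\ge a+b$. Since $\cF_j[-1]$ is
self-dual, we may take $b=m-2$ whenever the $*$-restriction of $\cF_j$ lies in
${}^pD^{\le-m}$.

Let $x=(x',D)\in\Zo^\be\times\bA^{\al-\al_j-\be}$, and let $l\geq1$ be the number
of distinct points of $D+\al_jz$. Partition $E$ according to $\be$, to $l$, and
to whether $z\in D$. For fixed such data, the pairs $(D,z)$ form a variety
$\Theta$ of dimension $l$. By Lemma \ref{along}, on $\Zo^\be\times\Theta$ each of
our three complexes is the product of $\IC_{\Zo^\be}$ with a complex on $\Theta$
whose stalks lie in degrees $\le-2l$. For $\cI^i_\al$ we use here that removing
one point of the defect leaves at least $l-1$ distinct points. If $z\in D$, the
bound improves to $-2l-2$ for $\cF_j$, and also for $\cI^i_\al$ when $l=1$.

If $z\in D$, the piece of $E$ is all of $\Zo^\be\times\Theta$. If $z\notin D$, it
is the subset where $z\in\pi(x')$. That subset is finite over
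$(\Zo^\be/\Ga)\times\Theta$, from which the complexes are pulled back, so the
perverse bounds improve by one. We obtain:
\[
\begin{array}{c|c|c|c}
 & a\text{ for }\cI_\al & a\text{ for }\cI^i_\al & b\\ \hline
z\in D & l & l,\text{ and }3\text{ if }l=1 & l\\
z\notin D & l+1 & l+1 & l-1
\end{array}
\]
This proves the first claim. It proves the second except on the piece with
$z\notin D$ and $l=1$, that is, with $D=0$. There $\iota_j^*\cI^i_\al$ is
$\delta_{ij}\cF_j$. Since $\pi$ is flat, the complement of $E^\circ$ in this piece
lies over a proper closed subset of $\Zo^{\al-\al_j}$. By the support conditions
for $\IC$, both $a$ and $b$ increase by one on it, and $a+b\ge4$.
\end{proof}

Over $U$ the map $\iota_j$ is the restriction of
$\varphi:(Z^{\al-\al_j}\times Z^{\al_j})_{\mathrm{disj}}\to Z^\al$ to the line
$\{y=0\}$ of the plane $Z^{\al_j}=\Spec\C[z,y]$. So
$\iota_j^*\cI_\al=\cF_j$ over $U$. By Lemma \ref{support} this extends uniquely
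to an equivariant morphism $\iota_j^*\cI_\al\to\cF_j$. By adjunction and Verdier
duality we get
\[
e_j:\cI_\al\to\cI^j_\al,\qquad f_j:\cI^j_\al\to\cI_\al[2].
\]
At a general point of the divisor these are the restriction map and the Gysin
map. They are classes in $\mathrm{Ext}^1$ between two intersection complexes, so
the support conditions show that they are determined by this property, also on
any \'etale chart. In particular they are compatible with factorization:
$\varphi^*e_j=e_j\boxtimes1+1\boxtimes e_j$, and likewise for $f_j$.

\subsection{The commutation relation}
Let $\cI^{ij}_\al$ be the direct image of
$\cI_{\al-\al_i-\al_j}\boxtimes\C_{\bA^1}[2]\boxtimes\C_{\bA^1}[2]$ in $Z^\al$.
The morphism $e_j$ on $Z^{\al-\al_i}$ induces $e_j':\cI^i_\al\to\cI^{ij}_\al$.
The morphism $f_i$ on $Z^{\al-\al_j}$ induces $f'_i:\cI^{ij}_\al\to\cI^j_\al[2]$.

\begin{prop}\label{comm}
In $\Hom_A(\cI^i_\al,\cI^j_\al[2])$ we have
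$e_jf_i-f'_ie'_j=\delta_{ij}(\ell_\al-\ell_{\al-\al_i})$.
\end{prop}

\begin{proof}
By adjunction this is an identity between morphisms
$\iota_j^*\cI^i_\al\to\cF_j[2]$. By Lemma \ref{support} it can be checked over
the open set $U^+=U\cup E^\circ$.

Near each point of $U^+$, the map $\iota_j$ is analytically an inclusion
$N\times\{0\}\subset N\times\bA^1$. Over $U$ this is factorization, and at points
of $E^\circ$ it is Lemma \ref{A:two}. So over $U^+$ the morphism $e_j$ is the
tautological isomorphism $\iota_j^*\cI_\al\cong\cF_j$, and $f_j$ is the Gysin map
of this immersion. Over $U$, the function $\varphi^*F_\al$ is
$yF_{\al-\al_j}$ times a unit. At points of $E^\circ$, the function
$F_{\al-\al_j}$ is a unit and $F_\al$ is a local equation of the image, again by
Lemma \ref{A:two}. Hence $dF_\al/F_{\al-\al_j}$ trivializes the conormal bundle
over $U^+$. The Euler class of the normal bundle is therefore
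$\ell_\al-\ell_{\al-\al_j}$.

A preimage of $\iota_j(x,z)$ under $\iota_i$ is determined by a point $z_1$ of
color $i$ in its defect. For $(x,z)\in U^+$, the point $z$ is not in the defect
of $x$. So there are two disjoint possibilities. Either $i=j$ and $z_1=z$; or
$z_1$ lies in the defect of $x$, which forces $(x,z)\in U$. Accordingly, over
$U^+$,
\[
\iota_j^*\cI^i_\al=\delta_{ij}\cF_j\ \oplus\ \bigl(\cI^i_{\al-\al_j}\boxtimes\C_{\bA^1}[2]\bigr).
\]
On the first summand $e'_j$ vanishes, and $e_jf_i$ is the Euler class by the
self-intersection formula. On the second summand $e'_j$ is the identity, and
$e_jf_i=f_i\boxtimes1=f'_i$ by compatibility with factorization.
\end{proof}

Put
\[
\cV_\al=\coH_{c,A}(Z^\al,\cI_\al),\qquad\cC_\al=\coH_{c,A}(\bA^\al,\cP_\al).
\]
We have $\coH_{c,A}(\bA^1,\C[2])=S$ and
$\iota_j^{-1}(\bA^\al)=\bA^{\al-\al_j}\times\bA^1$. So $e_i$ and $f_i$ act on
$\cV=\bigoplus\cV_\al$ and on $\cC=\bigoplus\cC_\al$, compatibly with the
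restriction $\cV\to\cC$. By Proposition \ref{comm} they satisfy \eqref{rel}. The
$e_i$ also act on $\bigoplus C_\al$.

\subsection{Absence of singular vectors}

\begin{prop}\label{nosing}
The space $C_\al$ lives in degree $0$. For $\al\ne0$ the map
$(e_j):C_\al\to\bigoplus_jC_{\al-\al_j}$ is injective.
\end{prop}

\begin{proof}
This is clear for $|\al|\le1$, and we argue by induction. Put
$Z^*=Z^\al\setminus\bA^\al$. It is the union of the $Z^\al_\be$ with $\be\ne0$,
and by Lemma \ref{along}(2)
\[
\coH_c(Z^\al_\be,\cI_\al)=\coH_c(\Zo^\be,\IC)\ot C_{\al-\be}.
\]
By induction and Proposition \ref{vanishing}, this lives in degrees $\ge1$, and
in degrees $\ge2$ unless $\be$ is simple. The strata with $\be$ simple are closed
in $Z^*$. Hence $\coH^k_c(Z^*,\cI_\al)=0$ for $k\le0$, and
$\coH_c^1(Z^*,\cI_\al)$ embeds in $\bigoplus_i\coH^1_c(Z^\al_{\al_i},\cI_\al)$.

As $Z^\al$ is a cone, $\coH_c(Z^\al,\cI_\al)$ is the cofiber at the vertex, which
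lives in degrees $\geq1$. So for $k\le0$ the connecting map
$C_\al^k\to\coH^{k+1}_c(Z^*,\cI_\al)$ is injective. Together with Lemma
\ref{along}(1), this shows that $C_\al$ lives in degree $0$. It also gives an
injection
\[
C_\al\hookrightarrow\bigoplus_i\coH^1_c(\Zo^{\al_i},\IC)\ot C_{\al-\al_i}.
\]
Connecting maps commute with the morphism of complexes $e_j$. On the right side
$e_j$ acts by $1\ot e_j$, by compatibility with factorization and the remark
after Lemma \ref{along}. These maps are jointly injective by induction, since
$\al\neq\al_i$.
\end{proof}

In particular $\cC_\al=C_\al\ot S$, and Lemma \ref{along}(3) always applies.

\subsection{Identification of the lattices}

\begin{thm}\label{zastava}
There are isomorphisms of graded $S$-modules $\cV\cong\M$ and $\cC\cong\M^\vee$,
commuting with the $e_i$, under which the restriction $\cV\to\cC$ is the
Shapovalov map.
\end{thm}

\begin{proof}
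Consider the maps
\[
\cV_\al\longrightarrow\cC_\al\longrightarrow\coH_A(\bA^\al,\cP_\al)=\coH_A(Z^\al,\cI_\al).
\]
As $Z^\al$ is a cone, the two outer modules are free and dual to each other. By
\S\ref{conv}(d), applied to the functions $F_\be$ on the strata, the first map
becomes an isomorphism after inverting the $\ell_\be$ with $0\neq\be\le\al$. The
second becomes an isomorphism after inverting $\hb$, because loop rotation has
one fixed point on $\bA^\al$. We get a nondegenerate bilinear form
$\langle\ ,\ \rangle$ on $\cV_K=\cV\ot_SK$, for which $\cV[\hb^{-1}]$ and
$\cC[\hb^{-1}]$ are dual lattices. The morphisms $e_i$ and $f_i$ are Verdier
dual, and $\bA^1$ has Euler class $-\hb$. Hence
\begin{equation}\label{adjoint}
\langle f_ix,y\rangle=\pm\hb\,\langle x,e_iy\rangle ,
\end{equation}
with a sign independent of $x$ and $y$.

By Proposition \ref{nosing}, no nonzero vector of $\cV_K$ outside weight $0$ is
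killed by all the $e_i$. By \eqref{adjoint}, $\cV_K$ is then generated from
$1\in\cV_0$ by the $f_i$. The module $\M_K$ has the same two properties, by
\S\ref{ss:verma}. A module satisfying \eqref{rel} with these properties is
unique: it is the span of the words in the $f_i$, modulo the combinations on
which all words of the same length in the $e_i$ vanish. So $\cV_K=\M_K$.

It follows that the $e_i$ define an action of $\n$ on $\bigoplus C_\al$, and that
$\dim C_\al=\dim U(\n)_\al$. The map $C_\al\to U(\n)_\al^*$ sending $c$ to
$u\mapsto uc\in C_0$ is injective by Proposition \ref{nosing}, hence bijective.
Thus $\cC=\M^\vee$ inside $\M_K$.

The lattice $\M[\hb^{-1}]$ is spanned by the words in the $f_i$. By
\eqref{adjoint} its dual lattice is $\M^\vee[\hb^{-1}]=\cC[\hb^{-1}]$. Therefore
$\cV[\hb^{-1}]=\M[\hb^{-1}]$. At the prime $(\hb)$ both $\cV$ and $\M$ coincide
with $\cC$, since no $\ell_\be$ lies in this prime. So the free modules $\cV$ and
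$\M$ agree at all primes of height one, and they are equal.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Adding a vertex}\label{ss:vertex}
Fix $\la$. Put $I'=I\sqcup\{\infty\}$, with $\infty$ as smallest element and
$c_{\infty i}=-\la_i$. Primes refer to $I'$. Thus $A'=A\times T_\infty$ and
$S'=S[\nu_\infty]$. The letters $\al,\be,\ga$ still denote elements of $Q_+$, not
involving $\al_\infty$. We have
\begin{equation}\label{CB}
\Zo^{\al+\al_\infty}\cong\bA^1\times\Gm\times\W^\la_{\la-\al},
\end{equation}
where the first two coordinates are $w_\infty$ and $F_{\al+\al_\infty}$. Indeed,
translation splits off $w_\infty$, and $F_{\al+\al_\infty}$ is a unit of
$T_\infty$-weight one. By Lemma \ref{leading}, the $T_\infty$-invariant functions
are spanned by the standard products with $n_\infty=0$. At $w_\infty=0$ their
factors become the monopole operators of \S\ref{ss:slices}.

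\begin{proof}[Proof of Lemma {\rm\ref{slices}}]
(1) Let $x\in R^\la_\mu$, and suppose that the part of $\pi(x)$ away from $0$ has
degree $\be\ne0$. Apply Corollary \ref{fact} to $\Zo^{\al+\al_\infty}$, splitting
off this part. The unit $F_\be$ of the factor $\Zo^\be$ is a combination of the
$\m^+_\be(f)$, with coefficients functions on
$(\bA^\be\times\bA^{\al+\al_\infty-\be})_{\mathrm{disj}}$, because there the
functions $f(J)$ separate $\Sigma'$ from the other subsets. This contradicts
$x\in R^\la_\mu$. So $\pi(x)=\al\cdot0$. At a fixed point all monopole operators
with $\ga\ne0$ vanish, so there is at most one such point.

The substitution $y_r\mapsto\rr^{-1_{\{r\}}}$ sends $\rr^n$ to $\rr^{-n}$. It is
therefore an involution of $\W^\la_\mu$ that exchanges attracting and repelling
sets. Now apply \S\ref{conv}(b).

(2) Since $\mu$ is a weight of $V$, each connected component of the support of
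$\al$ contains a vertex with $\la_i>0$ \cite[\S11.2]{Kac}. So \eqref{Delta} is
positive for $\ga\ne0$.
\end{proof}

\subsection{The algebraic side}
Grade $\g'$ by the coefficient of $\al_\infty$. Then
$\g'_0=\g\oplus\C h_\infty$. The $\g$-module $\g'_{-1}$ is integrable and
generated by the vector $f_\infty$ of highest weight $\la$, so it is $V$
\cite[Cor.~10.4]{Kac}. The invariant form identifies $\g'_1$ with its graded
dual. By the Poincar\'e--Birkhoff--Witt theorem,
\[
\M'^\vee_{\al+\al_\infty}=\Hom\bigl(\g'_1,\M^\vee\ot_SS'\bigr)_\al=(V\ot\M^\vee)_\al\ot_SS',
\]
where $\xi$ corresponds to the map $x\mapsto x\xi$. This identification commutes
with $\n$. Similarly, multiplication identifies $(V\ot\M)_\al\ot_SS'$ with
$\M'_{\al+\al_\infty}$, up to a shift of grading.

For $x\in\g'_1$, $v\in\g'_{-1}$ and $m\in\M$ we have $x(vm)=[x,v]m$, and
$[x,v]\in(x,v)h_\infty+\g$. So the Shapovalov map of $\g'$ factors as
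\begin{equation}\label{algfact}
\M'_{\al+\al_\infty}\xrightarrow{\ \nu_\infty-\Omega\ }(V\ot\M)_\al\ot_SS'
\hookrightarrow(V\ot\M^\vee)_\al\ot_SS',
\end{equation}
where $\Omega$ is an $S$-linear endomorphism of $(V\ot\M)_\al$. In particular
$(V\ot\M)_\al$ maps isomorphically onto the cokernel of the first arrow.

\subsection{The topological side}
Put $Z'=Z^{\al+\al_\infty}$ and $\cI=\IC_{Z'}$. Let $Z'_0$ be the fixed locus of
$T_\infty$, that is, the union of the strata $Z'_\be$. Its complement $Y$ is the
union of the strata $Z'_{\be+\al_\infty}$. Let $\widehat R\subset Z'$ be the zero
set of the $\m^+_\ga(f)$ with $0\ne\ga\in Q_+$. Then
$\widehat R\cap Z'_0=\bA^{\al+\al_\infty}$.

For an $A'$-stable locally closed $X\subset Y$ put
$\bH^k(X)=\coH^{k+1}_{c,A'}(X,\cI)$, regarded as an $S$-module. By \eqref{CB} and
Lemma \ref{along}(3) we have, compatibly with weights,
\begin{equation}\label{pieces}
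\begin{aligned}
\bH(Z'_{\be+\al_\infty})&=\coH_{c,A}(\W^\la_{\la-\be},\IC)\ot C_{\al-\be},\\
\bH(Z'_{\be+\al_\infty}\cap\widehat R)&=\coH_{c,A}(R^\la_{\la-\be},\IC)\ot C_{\al-\be}.
\end{aligned}
\end{equation}
Put $\cN_\al=\bH(Y)$ and $\cD_\al=\bH(Y\cap\widehat R)$. For $i\in I$, the
preimage under $\iota_i$ of each of $Z'_0$, $Y$ and $\widehat R$ is the product
of the corresponding subset for $\al-\al_i$ with $\bA^1$. So the $e_i$ act on all
these modules, and they commute with the long exact sequences below.

\begin{prop}\label{tensor}
There are isomorphisms of graded $S$-modules $\cN_\al\cong(V\ot\M)_\al$ and
$\cD_\al\cong(V\ot\M^\vee)_\al$, commuting with the $e_i$, under which
restriction $\cN_\al\to\cD_\al$ is the inclusion. The module $\cN_\al$ is pure.
The space $\Phi^\la_\mu$ lives in degree $0$ and has dimension $\dim V_\mu$.
\end{prop}

\begin{proof}
The group $T_\infty$ contracts $Z'$ onto the cone $Z'_0$. So
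$P=\coH_{c,A'}(Z'_0,\cI)$ is pure and free over $S'$. By Theorem \ref{zastava}
for $I'$, restriction factors the Shapovalov map as
\[
\M'_{\al+\al_\infty}\longrightarrow P\longrightarrow\M'^\vee_{\al+\al_\infty}.
\]
By \S\ref{conv}(d), the first arrow becomes invertible after inverting the
$\ell_{\be+\al_\infty}$, which are monic in $\nu_\infty$. The second becomes
invertible after inverting the $\ell_\be$, which lie in $S$. The two arrows of
\eqref{algfact} likewise become invertible after inverting a monic polynomial in
$\nu_\infty$ and a nonzero element of $S$, respectively. A prime of height one in
$S'$ cannot contain elements of both kinds. So the middle terms of the two
factorizations agree at every such prime, and $P=(V\ot\M)_\al\ot_SS'$.

The long exact sequence for $Z'_0\subset Z'$ now shows that $\cN_\al$ is the
cokernel of $\nu_\infty-\Omega$. Hence it is pure, and the connecting map
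identifies $(V\ot\M)_\al$ with it.

The connecting map for $\bA^{\al+\al_\infty}\subset\widehat R$ restricts to
$\delta:(V\ot\M^\vee)_\al\to\cD_\al$. It extends the composite
$(V\ot\M)_\al\cong\cN_\al\to\cD_\al$. By \eqref{pieces} and the localization
theorem this composite is an isomorphism over $K$, and so is $\delta$.

By Lemma \ref{slices}(1), the modules on the second line of \eqref{pieces} are
pure and free. So the long exact sequences for the strata of $Y\cap\widehat R$
break into short ones. Thus $\cD_\al$ is free, with generators given by
$\bigoplus_\be\Phi^\la_{\la-\be}\ot C_{\al-\be}$. By the symmetry in Lemma
\ref{slices}(1), the degrees of these generators add up to $0$. The source of
$\delta$ is generated in degree $0$. So $\det\delta$ is a nonzero element of
degree $0$, and $\delta$ is an isomorphism.

It follows that $\Phi^\la_\mu$ lives in degree $0$, and that
\[
\sum_\be\dim\Phi^\la_{\la-\be}\dim C_{\al-\be}=\sum_\be\dim V_{\la-\be}\dim C_{\al-\be}.
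\]
As this holds for every $\al$, we get $\dim\Phi^\la_\mu=\dim V_\mu$.
\end{proof}

\subsection{Proof of the main results: quantum case}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]
Let $Y^\circ=\Zo^{\al+\al_\infty}$ be the open stratum of $Y$. Extension by zero
from $Y^\circ$ gives a commutative square
\[
\begin{array}{ccc}
\coH_{c,A}(\W^\la_\mu,\IC)&\xrightarrow{\ j\ }&\cN_\al=(V\ot\M)_\al\\[2pt]
\downarrow{\scriptstyle\ktop}&&\downarrow\\[2pt]
\Phi^\la_\mu\ot S&\longrightarrow&\cD_\al=(V\ot\M^\vee)_\al .
\end{array}
\]
The complexes $\cI^i_{\al+\al_\infty}$ vanish on $Y^\circ$, so both horizontal
maps land in $\n$-invariants. The lower one is injective, by the short exact
sequences in the last proof. By \eqref{cofree} its degree $0$ part is an
injection $\Phi^\la_\mu\to V_\mu$, which is bijective by Proposition
\ref{tensor}. This is our identification. With it, $\ktop=\kalg\circ j$.

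By the localization theorem $\ktop$ is an isomorphism over $K$. So its kernel is
the torsion submodule, and the image of $j$ has the same rank as
$\cM^{\mathrm{alg}}_{\la,\mu}=\cN_\al^\n$. It remains to show that this image is
saturated in $\cN_\al$.

For a union $X$ of strata of $Y$, the group $\bH^k(X)$ has weights $\le k$ by
\eqref{pieces}. Put $\omega(X)=\bigoplus_k\gr^W_k\bH^k(X)$; this is an
$S$-module. If $X_1\subset X$ is open with complement $X_2$, the weight bound
gives an exact sequence
\begin{equation}\label{leftexact}
0\to\omega(X_1)\to\omega(X)\to\omega(X_2).
\end{equation}
We have $\omega(Y)=\cN_\al$, by purity. So $\omega(Y^\circ)$ embeds in the free
module $\cN_\al$, and it is the image of $j$. In particular the top weight part
$\bigoplus_k\gr^W_k\coH^k_{c,A}(\W^\la_\mu,\IC)$ is torsion-free.

This holds for every $\mu\le\la$. By \eqref{pieces}, $\omega$ of each stratum of
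$Y$ is therefore torsion-free. By \eqref{leftexact} and induction on the number
of strata, so is $\omega(Y\setminus Y^\circ)$. By \eqref{leftexact} once more,
the cokernel of $j$ embeds in $\omega(Y\setminus Y^\circ)$. Hence the image of
$j$ is saturated, and equals $\cM^{\mathrm{alg}}_{\la,\mu}$.

The assertion about dominant weights follows from Lemma \ref{slices}(2).
\end{proof}

\subsection{Proof of the main results: classical case}

\begin{proof}[Proof of Theorem {\rm\ref{classical}}]
Replace $A'$ by $T\times T_\infty$ in the definition of $\bH$. Since $\cN_\al$
and $\cD_\al$ are free, the Gysin sequence shows that they are replaced by their
reductions modulo $\hb$. The map
$(V\ot\Sym(\g/\n))_\al\to(V\ot\M^\vee/\hb\M^\vee)_\al$ is still injective, by
\S\ref{ss:verma}. The localization theorem still applies, because $R^\la_\mu$
contains the $T$-fixed locus. The preceding proof can now be repeated word for
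word over $\bar S$.
\end{proof}

\section{Complementary results and applications}\label{sec:appl}

\subsection{Freeness of the module of intertwiners}
Recall that the $q$-analogue of weight multiplicity \cite{Vi} is given by
\[
\sum_\mu m^\la_\mu(q)e^\mu=\operatorname{ch}V\cdot\prod_{\be>0}
\Bigl(\frac{1-e^{-\be}}{1-qe^{-\be}}\Bigr)^{\mult\be}.
\]
The following statement involves no geometry. For the related cohomology
vanishing in affine type, see \cite{Sl}.

\begin{cor}
Let $\mu$ be a dominant weight of $V$. Then $\cM^{\mathrm{alg}}_{\la,\mu}$ is a
free $S$-module. Its number of generators in degree $2k$ is the coefficient of
$q^k$ in $m^\la_\mu(q)$. Every $\n$-invariant in $(V\ot\Sym(\g/\n))_\al$ lifts to
an intertwiner; that is,
$\cM^{\mathrm{alg}}_{\la,\mu}/\hb\cong\overline\cM{}^{\mathrm{alg}}_{\la,\mu}$.
\end{cor}

\begin{proof}
Freeness and the last assertion follow from Theorems \ref{main} and
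\ref{classical} and Lemma \ref{slices}(2). Put
\[
E_\mu=\sum_{k,m}(-1)^k\dim\gr^W_m\coH^k_c(\W^\la_\mu,\IC)\,q^{m/2}.
\]
Compute the weight Euler characteristic of $\cN_\al$ in two ways, by
\eqref{pieces} and by Proposition \ref{tensor}. This gives
\[
\Bigl(\sum_\mu E_\mu e^\mu\Bigr)\prod_{\be>0}(1-e^{-\be})^{-\mult\be}
=\operatorname{ch}V\prod_{\be>0}(1-qe^{-\be})^{-\mult\be}.
\]
So $E_\mu=m^\la_\mu(q)$. For a dominant weight of $V$ the cohomology is pure, so
$E_\mu$ records the degrees of the generators.
\end{proof}

\appendix

\section{Explicit computations}\label{app}

\subsection{A function with constant bracket}

\begin{lem}\label{A:slice}
Suppose that $\la=0$ and $m=(\al,\al_i)\ge1$. Then the function
$\tau=\sum_{\bar r=i}w_r^{m-1}\rr^{-1_{\{r\}}}$ lies in $\cA_\al$, and
$\{\m^+_{\al_i}(1),\tau\}=\pm1$.
\end{lem}

\begin{proof}
The function $\tau$ is a monopole operator. Put $Q(z)=\prod_{\bar r=i}(z-w_r)$
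and $P(z)=\prod_{\bar s\ne i}(z-w_s)^{-c_{i\bar s}}$. For $r$ of color $i$ we
have $y_r\rr^{-1_{\{r\}}}=\pm P(w_r)/Q'(w_r)^2$, with a sign independent of $r$.
By \eqref{poisson}, $\{y_s,\rr^{-1_{\{r\}}}\}=0$ for $s\ne r$ of color $i$. So
the bracket equals
\[
\pm\sum_{\bar r=i}\frac{\partial}{\partial w_r}
\frac{w_r^{m-1}P(w_r)}{\prod_{\bar s=i,\,s\ne r}(w_r-w_s)^2}
=\pm\sum_{\bar r=i}\operatorname*{Res}_{z=w_r}\frac{z^{m-1}P(z)}{Q(z)^2}.
\]
The last fraction is a quotient of monic polynomials, and it has degree $-1$. So
its residues add up to $1$.
\end{proof}

\subsection{Zastava spaces of height two}

\begin{lem}\label{A:two}
Near a point of $E^\circ$, the map $\iota_j$ is an isomorphism onto a smooth
divisor in the smooth locus of $Z^\al$, and $F_\al$ is a local equation of this
divisor.
\end{lem}

\begin{proof}
By factorization we may assume that $\al=\al_j+\al_k$ and $x\in\Zo^{\al_k}$.

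If $k\ne j$, then $Z^\al$ is the hypersurface
$y_jy_k=\pm F_\al\,(w_j-w_k)^{-c_{jk}}$. Where $y_k\ne0$, the functions
$w_j,w_k,y_k,F_\al$ are coordinates, and $\iota_j$ is the inclusion of
$\{F_\al=0\}$.

If $k=j$, then $Z^\al=\bA^4$ is the space of pairs of polynomials
\[
Q=(X-w_1)(X-w_2),\qquad U=y_1(X-w_2)+y_2(X-w_1),
\]
and $F_\al=U(w_1)U(w_2)$. The map $\iota_j$ sends $((w,y),z)$ to the pair
$Q=(X-w)(X-z)$, $U=y(X-z)$. Where $U$ has degree one we can write $U=y(X-z)$, and
then $y$, $z$ and the coefficients of $Q$ are coordinates. In them
$F_\al=y^2Q(z)$, and $\iota_j$ is an isomorphism onto $\{Q(z)=0\}$.
\end{proof}

\begin{ex}
Let $\g=\mathf{sl}_2$ and $\al=n\al_1$. Then $Z^\al=\bA^{2n}$, and the normal
bundle of $\bA^\al$ has weights $\nu,\nu-\hb,\dots,\nu-(n-1)\hb$. So
$\cV_\al\subset\cC_\al$ is generated by $\prod_{k=0}^{n-1}(\nu-k\hb)$. This
agrees with the formula $e^nf^n\cdot1=n!\prod_{k=0}^{n-1}(\nu-k\hb)$ in $\M$.
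\end{ex}

\end{document}
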